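\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}
\newcommand{\bdy}{\partial}

\begin{document}
\title[Uniform finiteness and fast compression]{Uniform finiteness, ribbon predecessors, and fast compression of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of minimal compression bodies over which a pseudo-Anosov map extends is bounded in terms of the surface alone, and that on a fixed closed surface they can all be listed in time polynomial in the word length of the map. We also bound, in terms of the surface, the number of conjugacy classes to which an arbitrary diffeomorphism compresses. Consequently, the number of ribbon predecessors of a fibered knot is bounded by a function of its genus.
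\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic way to simplify a surface diffeomorphism is to extend it over a compression body and then restrict to the inner boundary. This operation underlies Bonahon's computation of the cobordism group of surface diffeomorphisms~\cite{Bon}, and Casson and Gordon showed that it describes the effect of a ribbon disk on the monodromy of a fibered knot~\cite{CG}. So one would like to know in how many ways a given diffeomorphism can be compressed, and how hard it is to find them.

Casson and Long proved that a pseudo-Anosov map $\psi$ has finitely many minimal compressions, and gave an algorithm to find them~\cite{CL}. Alishahi and Lipshitz recast that algorithm in terms of train tracks and bordered Floer homology and made it quantitative~\cite{AL}. On a closed surface of genus $g$ they test $O(M(\psi)^{18g-19})$ candidates, where $M(\psi)$ is an explicit number larger than the dilatation. Agol and Ren extended the finiteness theorem to all diffeomorphisms, up to symmetry, and showed that a fibered knot has finitely many predecessors under ribbon concordance~\cite{AR}. The last statement was proved independently by Baldwin, Hanselman, and Sivek~\cite{BHS}. The bounds given by these arguments depend on the map or the knot, and the algorithms search a set of curves whose size is in general exponential in the word length.

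In this paper, we remove the dependence on the map from the bounds and, for pseudo-Anosov maps of closed surfaces, the exponential search from the algorithm. To state the results, define a \emph{compression} of a diffeomorphism $\phi$ of $S$ to be a compression body with outer boundary $S$ over which $\phi$ extends. It is \emph{minimal} if it is nontrivial and contains no smaller nontrivial compression of $\phi$.

\begin{theorem}\label{thm:pA}
There is a universal constant $c$ with the following property. If $S$ is a compact, connected, oriented surface with first Betti number $n$, then every pseudo-Anosov map of $S$ has at most $n^{cn^2}$ minimal compressions.
\end{theorem}

A diffeomorphism of a boundary component of an irreducible $3$-manifold $Y$ \emph{partially extends} if it has a nontrivial compression contained in $Y$. Biringer, Johnson, and Minsky determined when a power of a pseudo-Anosov map partially extends~\cite{BJM}. Mullican showed that the power needed can be as large as half the genus~\cite{Mul}. It depends on nothing but the genus:

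\begin{corollary}\label{cor:powers}
Let $\psi$ be a pseudo-Anosov map of a genus $g$ boundary component of an irreducible $3$-manifold. If some positive power of $\psi$ partially extends, then so does $\psi^j$ for some $1\le j\le(2g)^{4cg^2}$.
\end{corollary}

A map which is not pseudo-Anosov can have infinitely many minimal compressions, as the identity does. Following Agol and Ren, we count them modulo the centralizer $Z(\phi)$ of $\phi$ in the mapping class group. We say $\phi$ \emph{compresses to} the map it induces on the inner boundary of a compression.

\begin{theorem}\label{thm:general}
For every compact oriented surface $S$ there is a number $N(S)$ so that every diffeomorphism $\phi$ of $S$
\begin{enumerate}
\item has at most $N(S)$ minimal compressions modulo $Z(\phi)$, and
\item compresses to at most $N(S)$ diffeomorphisms, up to isotopy and conjugacy.
\end{enumerate}
\end{theorem}

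Write $J\le K$ if there is a ribbon concordance from $J$ to $K$, that is, a concordance with no local maxima~\cite{Gor}.

\begin{corollary}\label{cor:knots}
For every $g$ there is a number $N(g)$ so that, for every fibered knot $K\subset S^3$ of genus $g$, there are at most $N(g)$ knots $J$ with $J\le K$.
\end{corollary}

The proof of Theorem~\ref{thm:pA} can be turned into an efficient algorithm:

\begin{theorem}\label{thm:alg}
Fix a closed surface $S$ of genus at least $2$ and a finite generating set for its mapping class group. There is an algorithm which, given a word representing a pseudo-Anosov map $\psi$, lists all minimal compressions of $\psi$ in time polynomial in the length of the word. In particular, it decides in polynomial time whether $\psi$ extends over some nontrivial compression body.
\end{theorem}

We do not make the constants in Theorem~\ref{thm:general} and Corollary~\ref{cor:knots} explicit. Also, deciding whether $\psi$ extends over a handlebody can require compressing reducible or periodic maps of the inner boundary, and we do not analyze the running time of that step.

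The main difficulty in Theorem~\ref{thm:pA} is to find one meridian of each compression. Casson and Long find one whose length is bounded in terms of $\psi$. We make no attempt to bound lengths. Instead, we keep track of a subsurface $V$ and a meridian which leaves $V$ at most once, along a known arc, and is arbitrary inside $V$. Surgery along a meridian close to the unstable lamination either identifies a meridian, shrinks $V$, or enlarges the family of arcs that can be completed through $V$ to meridians. Each step involves boundedly many choices, and the number of steps is bounded by topology.

\begin{convention}
Surfaces and $3$-manifolds are compact and oriented. Diffeomorphisms of $S$ preserve orientation, and need not fix $\bdy S$ pointwise. Unless we say otherwise, $S$ is connected, $\chi(S)<0$, and $n=b_1(S)$. Geodesics refer to a hyperbolic metric with geodesic boundary. The constants in $O(\cdot)$ are universal, while \emph{bounded} means bounded in terms of $S$.
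\end{convention}

The paper is arranged as follows. Section~\ref{sec:background} reviews compression bodies and bounds the number of minimal compressions with a given meridian. Section~\ref{sec:meridian} finds the first meridian and proves Theorem~\ref{thm:pA} and Corollary~\ref{cor:powers}. Section~\ref{sec:reducible} proves Theorem~\ref{thm:general} and Corollary~\ref{cor:knots}. Section~\ref{sec:alg}, which does not depend on Section~\ref{sec:reducible}, proves Theorem~\ref{thm:alg}.

\section{Background on compression bodies and waves}\label{sec:background}

A \emph{curve} is a simple closed curve in the interior of $S$ which does not bound a disk; it may be peripheral. A \emph{multicurve} is a disjoint union of curves. If $S$ lies in the boundary of a $3$-manifold $Y$, a \emph{meridian} is a curve which is null-homotopic in $Y$ or, equivalently by Dehn's lemma, bounds a disk in $Y$.

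For a multicurve $A$, the \emph{compression body} $S[A]$ is obtained from $S\times[0,1]$ by attaching $2$-handles along $A\times\{0\}$ and filling the resulting spheres with balls. Its outer boundary is $S=S\times\{1\}$, and its inner boundary is what becomes of $S\times\{0\}$. We identify compression bodies which are diffeomorphic relative to $S$. We use two standard facts (see~\cite{Bon,CL,BV}).
\begin{enumerate}
\item[(C1)] If the components of $A$ are meridians of a compression body $C$, then $C$ is obtained by attaching a compression body to the inner boundary of $S[A]$. We write $S[A]\subset C$. In particular, $C$ is determined by its meridians, and $\phi$ extends over $C$ if and only if $\phi(C)=C$.
\item[(C2)] A strictly increasing chain of compression bodies has at most $3n$ steps. Indeed, by (C1) each step adds a new isotopy class to a defining multicurve.
\end{enumerate}

Let $M\subset S\subset\bdy Y$ be a union of disjoint simple closed curves, each null-homotopic in $Y$, and let $y$ be a curve transverse to $M$. A \emph{wave} is a subarc $\omega\subset y$ such that:
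\begin{itemize}
\item $\omega$ meets $M$ exactly in its two endpoints, and these lie on one component $m$;
\item $\omega$ approaches $m$ from the same side at both ends; and
\item $\omega\cup\beta$ is null-homotopic in $Y$ for one, and hence both, of the arcs $\beta\subset m$ between the endpoints.
\end{itemize}
The curve $\omega\cup\beta$ can be pushed off $M$. Pushing $\omega$ off $y$ toward $\beta$ leaves only the intersections of $y$ with the interior of $\beta$.

\begin{lemma}\label{lem:wave}
If $y$ is a meridian and meets $M$, then $y$ contains two waves with disjoint interiors.
\end{lemma}
\begin{proof}
Choose disjoint disks bounded by $M$, and a disk $D$ bounded by $y$ and transverse to them. Two subarcs of $y$ are cut off by arcs of intersection that are outermost in $D$. The ends of an arc of intersection have opposite signs, which gives the condition on sides, and the arc is homotopic both to $\omega$ and to $\beta$.
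\end{proof}

Call a multicurve $A$ \emph{taut} for $y$ if $y$ has no wave with respect to $A$ in the manifold $S[A]$. Every compression body is $S[A]$ for some $A$ which is taut for $y$. Indeed, given a wave, we can replace $m$ by the two curves $\omega\cup\beta$, discarding one if it is contractible. This preserves $S[A]$ and reduces $|A\cap y|$.

\begin{lemma}\label{lem:join}
Let $C_0$ be a compression body and $y$ a curve which is not a meridian of $C_0$. There is a list of at most $3n$ compression bodies, each strictly containing $C_0$, so that every compression body $C\supset C_0$ having $y$ as a meridian contains one on the list.
\end{lemma}
\begin{proof}
Write $C_0=S[A]$ with $A$ taut for $y$. If $A\cap y=\emptyset$, list $S[A\cup y]$. Otherwise, consider the arcs $\omega$ of $y\setminus A$ with both ends on the same side of the same component of $A$. For each, form $\omega\cup\beta$ and push it off $A$, to get a curve $a_\omega$. By tautness $a_\omega$ is not null-homotopic in $C_0$. So $S[A\cup a_\omega]$ strictly contains $C_0$, and $\omega$ is an essential arc in a non-annular component of $S$ cut along $A$. The compression body $S[A\cup a_\omega]$ depends only on the isotopy class of this arc. The arcs are disjoint, so there are at most $3|\chi(S)|\le 3n$ classes. By Lemma~\ref{lem:wave}, applied in $C$, some $a_\omega$ is a meridian of $C$.
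\end{proof}

The tree in the next proof is modeled on Casson and Long's~\cite[Section 2]{CL}. Their branching is indexed by pairings of intersection points, and Lemma~\ref{lem:join} makes it uniform.

\begin{proposition}\label{prop:tree}
For any diffeomorphism $\phi$ and curve $\gamma$, at most $(3n)^{3n}$ minimal compressions of $\phi$ have $\gamma$ as a meridian.
\end{proposition}
\begin{proof}
Build a tree of compression bodies with root $S[\gamma]$. A vertex $C_0=S[A]$ with $\phi(C_0)=C_0$ has no children. For any other vertex, (C2) implies that $\phi(C_0)\not\subset C_0$. Choose a component $y$ of $\phi(A)$ which is not a meridian of $C_0$, and let the children be the list from Lemma~\ref{lem:join}. The tree has at most $(3n)^{3n}$ leaves.

A compression $C$ with meridian $\gamma$ contains the root. If it contains a non-invariant vertex, then the chosen $y$ is a meridian of $\phi(C)=C$, so $C$ contains a child. Hence $C$ contains an invariant leaf, and equals that leaf if $C$ is minimal.
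\end{proof}

\section{Finding a meridian}\label{sec:meridian}

A geodesic lamination is a \emph{limit of meridians} if it is contained in a Hausdorff limit of geodesic meridians. The aim of this section is the following uniform replacement for Casson and Long's length bound. Related finiteness theorems for laminations are due to Long~\cite{Long} and Ackermann~\cite{Ack}.

\begin{theorem}\label{thm:candidates}
Let $\lambda^-$ and $\lambda^+$ be distinct minimal, filling laminations on $S$. There is a set $\Gamma$ of $n^{O(n^2)}$ curves so that, whenever $S\subset\bdy Y$ and both $\lambda^-$ and $\lambda^+$ are limits of meridians of $Y$, some curve in $\Gamma$ is a meridian.
\end{theorem}

Section~\ref{sec:states} defines states, which record partial information about a meridian. Section~\ref{sec:step} shows how to simplify a state, and Section~\ref{sec:start} produces the first one.

\subsection{States, frames, and spans}\label{sec:states}

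A \emph{domain} is a connected subsurface $V$ of the interior of $S$ whose boundary circles are non-contractible and not all peripheral. Write $V^c$ for the closure of $S\setminus V$. Euler characteristic gives $b_1(V)\le n$ and $b_1(V^c)\le n+1$. An \emph{outer arc} is a properly embedded arc in $V^c$ with both ends on $\bdy V$. A simple closed curve meeting $V^c$ in a single essential arc is not contractible, since a disk bounded by it would meet $V^c$ in a disk.

\begin{definition}
A \emph{state} is a pair $(V,u)$, up to isotopy of $S$, where $V$ is a domain, a disk, or a peripheral annulus, and $u$ is empty or an outer arc. It is \emph{realized} in $Y$ if some meridian $m$ has $m\cap V^c=u$. If $V$ is a disk or a peripheral annulus the state is \emph{terminal}; in that case there are at most two curves $m$ with $m\cap V^c=u$, up to isotopy.

A \emph{frame} for a domain $V$ is a union $\Sigma$ of disjoint, pairwise non-isotopic, essential arcs, each properly embedded in $V$ or $V^c$ with its ends on $\bdy V$, so that $\bdy V\cup\Sigma$ cuts $S$ into disks and peripheral annuli. A curve \emph{fits} $\Sigma$ if it can be isotoped to miss $\Sigma$ and to meet $\bdy V$ nontrivially and without bigons.
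\end{definition}

A surface $X$ with boundary contains at most $3b_1(X)$ disjoint, non-isotopic, essential arcs. In particular, a frame has $O(n)$ arcs.

Fix a domain $V$. A \emph{system} $U$ is a finite union of disjoint outer arcs. It is \emph{realized} if there is a union $M$ of disjoint simple closed curves, each null-homotopic in $Y$ and each meeting $V^c$ in one arc, with $M\cap V^c=U$. The \emph{span} $B$ of $U$ is a regular neighborhood of $\bdy V\cup U$ in $V^c$, together with those complementary components which are disks. Its \emph{frontier} is $\bdy B\setminus\bdy V$. Cutting $B$ along $U$ gives disks and annuli, and each annulus has exactly one boundary circle in the frontier.

The next lemma says that being realized depends only on the span. The surgery in its proof is Hatcher's~\cite{Hat}. A realized span plays the role that $I$-bundles play in Masur and Schleimer's study of the disk complex~\cite{MS}.

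\begin{lemma}\label{lem:span}
Let $U$ be a system with span $B$.
\begin{enumerate}
\item If $Q$ is a union of disjoint, properly embedded arcs in $B$, each with at least one end on $\bdy V$, then some system with span $B$ is disjoint from $Q$.
\item If $U$ is realized, then so is every system contained in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that if $M$ realizes $U$ and $a\subset B$ is an outer arc disjoint from $U$, then $U\cup a$ is realized. The arc $a$ cuts off a disk from $B$ cut along $U$. The rest of the boundary of this disk is a path made of segments of $\bdy V$ and sides of arcs $m\cap V^c$, for components $m$ of $M$. Replace each such side by the arc $m\cap V$, taken on the same side of $m$. The result is an embedded path in the boundary of $V$ cut along $M$. Push it into $V$, to get an arc $\delta$ disjoint from $M$ with $\bdy\delta=\bdy a$. The arcs $m\cap V$ and $m\cap V^c$ are homotopic in $Y$, so $a\cup\delta$ is null-homotopic, as required.

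Now make $U$ transverse to $Q$. If they meet, follow an arc of $Q$ from $\bdy V$ until it first hits $U$, in an arc $u$. Join this initial segment to each half of $u$ and push off, to get outer arcs $u',u''\subset B$ disjoint from $U$. The arcs $u,u',u''$ and three segments of $\bdy V$ bound a disk. So adding $u'$ and $u''$ and deleting $u$ preserves the span. It also lowers $|U\cap Q|$ by one and, by the first paragraph, takes a realized system to a realized system. Repeating this proves (1). For (2), let $Q$ be the given system, make $U$ disjoint from it, add the arcs of $Q$ one at a time, and delete the others.
\end{proof}

\subsection{Simplifying a state}\label{sec:step}

\begin{proposition}\label{prop:step}
Given a non-terminal state $(V,u)$ and a frame $\Sigma$ for $V$, there is a list of $n^{O(n)}$ curves and states $(V',u')$, with $V'\subset V$ and $b_1(V')<b_1(V)$, which has the following property. If $(V,u)$ is realized in $Y$ and some meridian $y$ fits $\Sigma$, then either a curve on the list is a meridian or a state on the list is realized.
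\end{proposition}

The list depends on neither $Y$ nor $y$, and its size does not depend on how complicated $u$ is.

\begin{proof}
The arcs of $y\setminus\bdy V$ lie in the complementary regions of $\bdy V\cup\Sigma$. The \emph{type} of such an arc is its isotopy class in its region, with the ends staying in $\bdy V\setminus\Sigma$. There are $O(n^2)$ types, and disjoint arcs use $O(n)$ of them. So there are $n^{O(n)}$ possibilities for the set of types used by $y$, and it suffices to make a list for each.

Fix the set of types, and let $P$ be a system with one arc of each type used in $V^c$. Isotope $y$ so that $y\cap V^c$ consists of parallel copies of arcs of $P$, in a very thin neighborhood of $P$. Call the components of $y\cap V$ \emph{passages}. The passages and the arcs of $P$ are essential.

Suppose a meridian $m$ misses a passage $w$, and $u'=m\cap V^c$ is empty or a single arc. Then $m\cap V$ lies in one component $V'$ of $V$ cut along $w$. Since $w$ is essential, $b_1(V')<b_1(V)$, and $V'$ is a domain, a disk, or a peripheral annulus. So $(V',u')$ is a realized state, which we say is obtained from $(V,u')$ by \emph{cutting}. Given $u'$, it is determined by the type of $w$, the order of the ends of $w$ and $u'$ in $\bdy V$, and the choice of component. There are $O(n)$ possibilities.

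\emph{Step 1.} Call a meridian $m$ \emph{straight} if $m\cap V^c$ is empty, or is a single parallel copy of an arc of $P$ and is disjoint from $y$. Put on the list the $O(n^2)$ states obtained by cutting from $(V,u')$, where $u'$ is empty or a parallel copy of an arc of $P$. We claim that if there is a straight meridian, then one of these is realized.

Choose a straight meridian $m$ minimizing $|m\cap y|$. It suffices to show that $m$ misses a passage. This is clear if $m\cap y=\emptyset$. Otherwise there is a wave $\omega$, and its ends lie in $V$. If $\omega$ contains a passage we are done. If not, $\omega$ meets $V^c$ in at most one arc. Let $\beta,\beta'$ be the arcs of $m$ between the ends of $\omega$, with $\beta\subset V$. If $\omega\cup\beta$ is not contractible, pushing it off $y$ gives a straight meridian with fewer intersections. If it is contractible, then $\omega\subset V$, and $\omega\cup\beta'$ gives a straight meridian with fewer intersections. Both contradict the choice of $m$.

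If $u$ is empty or inessential, a meridian realizing $(V,u)$ can be isotoped into $V$, and is then straight. So assume from now on that $u$ is essential.

\emph{Step 2.} Let $B$ be the span of a system containing an essential arc, and let $X$ be the closure of $V^c\setminus B$. Isotope $B$ so that its frontier forms no bigon with $P$; then the arcs of $P\cap X$ are essential in $X$. Choose a system $U=U(B)$ with span $B$ so that
\begin{itemize}
\item $U$ misses every component of $P\cap B$ which meets $\bdy V$,
\item every arc of $U$ is essential in $V^c$, and
\item $U$ forms no bigon with $P$.
\end{itemize}
The first condition can be arranged by Lemma~\ref{lem:span}(1), and the second by deleting arcs. For the third, an innermost bigon lies in $B$, and removing it creates no new intersections.

For an arc $e$ of $P\cap X$, let $B_e$ be the union of $B$, a neighborhood of $e$, and any complementary disks. Up to isotopy there are $O(n)$ such arcs. Associate to $B$ the following $O(n^2)$ items: the boundary circles of $X$ and of $X$ cut along each $e$, and the states obtained by cutting from $(V,u_B)$, where $u_B$ is one fixed arc of $U$.

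We claim that if $U$ is realized, then one of the following holds: one of these curves is a meridian, one of these states is realized, there is a straight meridian, or some $B_e$ is the span of a realized system.

Choose $M$ realizing $U$ with $|M\cap y|$ minimal. Its components are meridians. If $M$ misses a passage, then the component containing $u_B$ realizes one of the states. Otherwise Lemma~\ref{lem:wave} gives a wave $\omega$, ending on a component $m$, and $\omega$ contains no passage. Note that a subarc of $y\cap V^c$ with interior disjoint from $U$ meets $X$ in at most one arc. Indeed, between two such arcs it would lie in an annulus of $B$ cut along $U$, and so form a bigon with the frontier. There are three cases.

\emph{Both ends of $\omega$ are in $V$.} Let $\beta,\beta'$ be the arcs of $m$ between them, with $\beta\subset V$. If $\omega\cup\beta$ were contractible, then $\omega\subset V$, and replacing $m$ by $\omega\cup\beta'$ would reduce $|M\cap y|$. So $\omega\cup\beta$ gives a straight meridian.

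\emph{Both ends of $\omega$ are in $V^c$.} Then $\omega\subset V^c$. Let $\beta\subset U$ be the arc between its ends. As $U$ and $P$ form no bigon, $\omega\cup\beta$ is a meridian. The surface $V^c$ cut along $U$ consists of disks and a copy of $X$ with collars attached. In it, $\beta$ lies in the boundary, and $\omega$ either misses $X$ or meets it in a copy of one arc $e$. So $\omega\cup\beta$ is isotopic to a boundary circle of $X$, or of $X$ cut along $e$.

\emph{One end of $\omega$ is in $V$ and the other in $V^c$.} Then $\omega$ crosses $\bdy V$ exactly once, as does either arc $\beta$ of $m$ between its ends. Push $\omega\cup\beta$ off $M$, and let $u'$ be its outer arc. Then $U\cup u'$ is realized. By the first condition on $U$, the arc $\omega\cap V^c$ leaves $B$ before it reaches $U$. So it meets $X$ in a copy of exactly one arc $e$, and the span of $U\cup u'$ is $B_e$. This proves the claim.

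\emph{Step 3.} Form a tree whose root is the span of $u$ and in which the children of $B$ are the $B_e$. Add the items associated to all its vertices to the list. Passing from $B$ to $B_e$ strictly decreases the sum of $2b_1-1$ over the components of $X$, none of which is a disk. Initially this sum is at most $2n+2$. So the tree has $n^{O(n)}$ vertices.

By Lemma~\ref{lem:span}(2), $U(B)$ is realized whenever $B$ is the span of a realized system. This holds at the root. Apply Step 2 at a deepest vertex where it holds. The last alternative of the claim is then impossible, and each of the others gives the conclusion, using Step 1 for the third.
\end{proof}

\subsection{The first state}\label{sec:start}

Proposition~\ref{prop:step} will be applied with $y$ close to $\lambda^+$. The other lamination is needed only to get started, by a variant of Casson and Long's outermost arc argument. If $t$ is an arc transverse to $y$, a \emph{return} is a subarc of $y$ which meets $t$ exactly in its two ends.

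\begin{lemma}\label{lem:start}
Let $x$ and $y$ be geodesic meridians, and let $t$ be a segment of $x$ which has its ends off $y$ and crosses $y$ at least three times. Then a state $(V,u)$ of the following form is realized. For some regular neighborhood $W$ of the union of $t$ and at most three returns or parallel copies of returns, $V$ is a component of the complement of $W$, less a collar of $\bdy S$. The arc $u$, if nonempty, lies in $W$, runs parallel to $y$, and crosses $t$ at most twice.
\end{lemma}
\begin{proof}
Replace $x$ by a nearby parallel copy, disjoint from $t$. Consider the meridians $I\cup J$, where $J\subset x$ and $I\subset y$ are arcs, $I$ meets $J$ only in their common ends and from the same side, and $|I\cap t|\le2$. We include $x$ itself, with $I$ empty. Push $I$ off $y$ toward $J$, and let $m$ be such a meridian with the fewest intersections with $y$.

If $\omega$ is a wave for $m$, then $\omega$ and an arc of $J$ between its ends form a meridian, because $x$ and $y$ form no bigon. This meridian has fewer intersections with $y$, so $|\omega\cap t|\ge3$. Hence, whether or not $m$ meets $y$, there is a subarc $\alpha\subset y$ which is disjoint from $m$ and consists of two consecutive returns.

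Let $W$ be a thin neighborhood of the union of $t$, $\alpha$, and, if $|I\cap t|=2$, the part of the pushed-off arc $I$ between these two points. Then $u=m\cap W$ is empty or a single arc. Let $V$ be the complementary component containing the rest of $m$, less a collar of $\bdy S$.

The surface $W$ is not contained in a disk or a peripheral annulus. Otherwise $t\cup\alpha$, with its three intersection points, would lift to the universal cover or to the annular cover of a boundary component, and there two lifts of simple closed geodesics cross at most twice. Since $W$ is connected, it follows that $V$ is a domain, a disk, or a peripheral annulus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:candidates}]
Choose a segment $t_0$ of a leaf of $\lambda^-$ which crosses $\lambda^+$ and has its ends off $\lambda^+$. Let $\Sigma_0$ consist of one arc from each parallel class of arcs of $\lambda^+\setminus t_0$. There are $O(n)$ of these, and $t_0\cup\Sigma_0$ cuts $S$ into disks and peripheral annuli. Given $Y$, choose meridians $x$ and $y$ containing segments very close to $t_0$ and $\Sigma_0$. Then a segment $t\subset x$ and some returns of $y$ to $t$ form a graph isotopic to $t_0\cup\Sigma_0$. Every other return lies in a complementary region of this graph. So the state from Lemma~\ref{lem:start} belongs to a set of $n^{O(1)}$ states which does not depend on $Y$.

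For each domain $V$, realize $\bdy V$ by geodesics or by curves close and parallel to them, and choose disjoint arcs of $\lambda^+\setminus\bdy V$, one from each isotopy class. These form a frame $\Sigma_V$, because $\lambda^+$ fills. For any $Y$ as in the statement, some meridian contains arcs close to those of $\Sigma_V$, and so fits $\Sigma_V$.

Apply Proposition~\ref{prop:step} repeatedly, with these frames, starting from the initial set of states. Since $b_1(V)$ drops each time, after at most $n$ rounds only curves and terminal states remain, and there are $n^{O(n^2)}$ of them. Let $\Gamma$ consist of these curves and the curves determined by the terminal states.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pA}]
Let $\lambda^\pm$ be the laminations of the pseudo-Anosov map $\psi$. If a compression has a non-peripheral meridian $m$, then all the curves $\psi^j(m)$ are meridians, so $\lambda^+$ and $\lambda^-$ are limits of meridians. Hence every nontrivial compression has a meridian which is peripheral or lies in the set $\Gamma$ of Theorem~\ref{thm:candidates}. Now apply Proposition~\ref{prop:tree} to each of these curves.
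\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
If $\psi^k$ partially extends, the manifold contains a minimal compression $C$ of $\psi^k$. The map $\psi$ permutes the minimal compressions of $\psi^k$, and there are at most $(2g)^{4cg^2}$ of them. So $\psi^j(C)=C$ for some $j$ in the stated range.
\end{proof}

\section{Periodic and reducible diffeomorphisms}\label{sec:reducible}

In this section we deduce Theorem~\ref{thm:general} from the following statement.

\begin{proposition}\label{prop:general}
For every diffeomorphism $\phi$ of $S$ there is a set $\Gamma$ of boundedly many curves so that every nontrivial compression of $\phi$ has a meridian in $Z(\phi)\cdot\Gamma$.
\end{proposition}

Put $\phi$ in Nielsen--Thurston form, with canonical reduction system $\sigma$ (see~\cite{FM}). The \emph{pieces} are the components of the complement of an invariant neighborhood of $\sigma$. We identify them with the components of $S$ cut along $\sigma$ when convenient. A piece is periodic or pseudo-Anosov according to its first return map. If a mapping class supported in a piece with return time $r$ commutes with $\phi^r$, then the product of its conjugates by $1,\phi,\dots,\phi^{r-1}$ lies in $Z(\phi)$.

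We first treat compressions with a meridian in some piece, and then the others. Agol and Ren give a finer classification of minimal compressions~\cite{AR}, which we will not need.

\subsection{Compressible pieces}

\begin{lemma}\label{lem:piece}
For each piece $F$ there is a set $\Gamma_F$ of boundedly many curves so that every compression with a meridian in $F$ has one in $Z(\phi)\cdot\Gamma_F$.
\end{lemma}
\begin{proof}
The first return map $f$ preserves the set of meridians in $F$. Put the boundary circles of $F$ in $\Gamma_F$, and suppose none of them is a meridian. If $f$ is pseudo-Anosov, apply Theorem~\ref{thm:candidates} to $F$, as in the proof of Theorem~\ref{thm:pA}.

If $f$ is periodic, give $F$ an invariant hyperbolic metric. Two shortest meridians in $F$ cannot cross. Otherwise, by Lemma~\ref{lem:wave}, one contains a wave of at most half its length, and this wave together with the shorter arc of the other straightens to a shorter meridian. So the shortest meridians form an $f$-invariant multicurve. The boundary of an invariant neighborhood of it is the preimage of a union of boundedly many disjoint circles in the orbifold $F/\langle f\rangle$.

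Such unions fall into finitely many orbits under the diffeomorphisms of the orbifold which fix its boundary and cone points. A finite index subgroup of these lifts to diffeomorphisms of $F$ which fix $\bdy F$ pointwise and commute with $f$, and these give elements of $Z(\phi)$. The resulting number of orbits depends only on the topological type of $(F,f)$, and there are finitely many such types.
\end{proof}

\subsection{Incompressible pieces}

Now let $C$ be a nontrivial compression with no meridian in any piece, and put $G=\pi_1(C)$. By the loop theorem, the fundamental group of each piece injects into $G$. The group $G$ is a free product of surface groups and a free group.

Fix a power $\psi$ of $\phi$ which preserves each piece and each side of each component of $\sigma$, and is trivial on the periodic pieces. Represent $\psi$ by a map which fixes $\sigma$ pointwise and is the identity on the periodic pieces, except for twists near those components of $\sigma$ with periodic pieces on both sides. These twists are nonzero, because $\sigma$ is canonical.

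The next lemma says, in effect, that two adjacent pseudo-Anosov pieces bound an $I$-bundle in $C$. This phenomenon is familiar (compare~\cite{Bon,BL}); we give a direct proof of the form we need.

\begin{lemma}\label{lem:neck}
There is a component $c$ of $\sigma$ so that:
\begin{enumerate}
\item the pieces $F$ and $F'$ on the two sides of $c$, which may be equal, are pseudo-Anosov;
\item for a point $*\in c$, the subgroups $H=\pi_1(F,*)$ and $H'=\pi_1(F',*)$ of $\pi_1(S,*)$ given by the two sides have the same image in $G$; and
\item some meridian meets $\sigma$ in exactly two points, both on $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m$ be a meridian minimizing $k=|m\cap\sigma|>0$. Call the components of $m\setminus\sigma$ the \emph{edges} of $m$. Let $y=\psi^j(m)$ with $j$ large; it also has $k$ edges. Take $m$, $y$, and $\sigma$ geodesic, perturbed to have no triple points, and choose transverse disks $D_m$ and $D_y$ bounded by $m$ and $y$.

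Suppose a wave of $y$ meets $\sigma$ in $s$ points. The two meridians it gives meet $\sigma$ in $2s+k$ points altogether, so $s\ge k/2$. Every arc of $D_m\cap D_y$ has a wave on each side in $D_y$, so it divides $y\cap\sigma$ into equal halves. The same holds for $m$. Disjoint arcs must do this in the same way. So if $m\cap y\ne\emptyset$, then $k$ is even, and all arcs of $D_m\cap D_y$ join one pair of opposite edges $a,a'$ of $m$, and one pair of opposite edges of $y$.

An edge of $m$ in a pseudo-Anosov piece meets $y$. If two consecutive edges lie in periodic pieces, then both meet $y$, since for large $j$ the geodesic $y$ spirals on both sides of the curve between them. In particular, $m\cap y\neq\emptyset$. In the second situation the consecutive edges must be opposite, so $m=aa'$. Then $\psi(m)=ac_2^sa'c_1^t$, where $c_1,c_2$ are the boundary loops at the ends of $a$ and $s,t\ne0$. Hence $ac_2^sa^{-1}c_1^t$ is trivial in $G$, and so in the piece containing $a$. This is impossible, because $a$ is essential.

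So no two consecutive edges lie in periodic pieces, and $k$ is $2$ or $4$. We may assume $a$ lies in a pseudo-Anosov piece $F$. Let $F'$ be the piece containing $a'$, and let $b$ be the part of $m$ from the end of $a$ to the start of $a'$. If $k=2$ then $b$ is a point. If $k=4$ then $F'$ is pseudo-Anosov and $b$ is an edge in a periodic piece. In both cases $\psi$ fixes $b$. Let $H$ and $H'$ be the fundamental groups of $F$ and $F'$ based at the two ends of $b$.

For large $j$, the edge $a$ and the corresponding edge $a_j$ of $y$ are far apart in the arc and curve graph of $F$. So they intersect, and $a\cup a_j$ carries $\pi_1(F)$. Each point $p\in a\cap a_j$ is joined by an arc $\eta_p$ of $D_m\cap D_y$ to a point $p'\in a'\cap a'_j$. A path from $p$ to $q$ in $a$ or $a_j$ is homotopic, in $D_m$ or $D_y$, to the path that follows $\eta_p$, goes from $p'$ to $q'$ in $a'$ or $a_j'$, and returns along $\eta_q$. Also, $\eta_p$ is homotopic to the path in $m$ through $b$. Therefore $H\subset bH'b^{-1}$ in $G$.

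This defines an injection $\theta\colon H\to H'$ which commutes with $\psi_*$. Since $\psi_*$ is not the identity on $H$, the piece $F'$ is pseudo-Anosov also when $k=2$. By symmetry, $\theta$ is an isomorphism. The fixed subgroups of $\psi_*$ in $H$ and $H'$ are generated by the boundary loops $c$ and $c'$ at the basepoints, so $c=b(c')^{\pm1}b^{-1}$ in $G$. If $k=4$, this relation holds in the piece containing $b$, which is impossible because $b$ is essential. So $k=2$, and (1) and (2) hold.

If the second point of $m\cap\sigma$ lies on a component $c_2\ne c$, the boundary of a neighborhood of $m\cup c_2$ is a meridian as in (3).
\end{proof}

So $C$ determines a pair $(c,\theta)$, where $\theta\colon H\to H'$ is the isomorphism given by the identification in $G$. It fixes the loop $c$ and commutes with $\psi_*$.

\begin{lemma}\label{lem:same}
If two such compressions determine the same pair $(c,\theta)$, then the meridian $m$ given by Lemma~\ref{lem:neck}(3) for the first is also a meridian of the second.
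\end{lemma}
\begin{proof}
The group $\pi_1(F\cup c\cup F',*)$ contains $m$. If $F\ne F'$ it is generated by $H$ and $H'$. If $F=F'$ it is generated by $H$ and an element conjugating $H$ to $H'$. So its image in the fundamental group of either compression normalizes $H$, and its action on $H$ is determined by $\theta$. The element $m$ acts trivially in the first compression, and hence in the second. In a free product of surface groups and a free group, a non-abelian subgroup has trivial centralizer. So $m$ is null-homotopic in the second compression.
\end{proof}

\begin{lemma}\label{lem:pairs}
Modulo $Z(\phi)$, boundedly many pairs $(c,\theta)$ occur.
\end{lemma}
\begin{proof}
Fix $c$. The peripheral conjugacy classes in $H$ and $H'$ are exactly the $\psi$-periodic ones. So $\theta$ preserves them, and is induced by a homeomorphism $h\colon F\to F'$, possibly reversing orientation, which conjugates $\psi|_F$ to $\psi|_{F'}$ up to isotopy. Two isomorphisms $\theta$ with isotopic $h$ differ by conjugation by a power of $c$. They are therefore related by a power of the multitwist about the $\phi$-orbit of $c$, which lies in $Z(\phi)$. It remains to count the possible $h$.

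Let $E$ be the centralizer of $\psi|_F$ in the extended mapping class group of $F$. Any two choices of $h$ differ by an element of $E$. Let $L\colon E\to\mathbb R$ be the logarithm of the factor by which an element scales the unstable measure. The image of $L$ is infinite cyclic, and its kernel is finite~\cite{McC}, hence of bounded order. Let $f=\phi^r|_F\in E$ be the first return map.

Suppose $F'$ is not in the $\phi$-orbit of $F$. Choose $e\in E$ so that $L(e)$ generates the image. A bounded power $e^s$ is central in $E$, preserves orientation, and fixes each boundary circle and each prong there. Take its representative which fixes $\bdy F$ and has fractional Dehn twist coefficients zero, and extend by the identity. This mapping class is determined by $e^s$, so it commutes with $\phi^r$. It gives an element of $Z(\phi)$ which acts by $e^s$ on $F$ and trivially on $F'$. Since $\langle e^s\rangle$ has bounded index in $E$, there are boundedly many $h$ modulo $Z(\phi)$.

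Suppose instead that $F'=\phi^i(F)$, and put $e=h^{-1}\phi^i\in E$. Up to conjugation in $G$, the automorphisms of $G$ induced by $\phi^i$ and $\phi^r$ restrict on $H$ to $e_*$ and $f_*$. So $e^rf^{-i}$ acts on $H$ as conjugation by an element of the normalizer of $H$ in $G$. By the Kurosh theorem, this normalizer is a nontrivial free product or a closed hyperbolic surface group. In such a group, a nontrivial finitely generated normal subgroup has finite index~\cite{Bau,Gre}. Hence $e^rf^{-i}$ has finite order, and $L(e)=iL(f)/r$. This leaves at most $|\ker L|$ choices for $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Take the union of the sets $\Gamma_F$. For one pair $(c,\theta)$ in each of the orbits counted in Lemma~\ref{lem:pairs}, choose a compression giving that pair and add its meridian from Lemma~\ref{lem:neck}(3). By Lemmas~\ref{lem:piece} and~\ref{lem:same}, the resulting set has the required property.
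\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For connected $S$ with $\chi(S)<0$, part (1) follows from Propositions~\ref{prop:general} and~\ref{prop:tree}. A sphere, disk, or annulus has at most one nontrivial compression body. On the torus, a map other than $\pm\mathrm{id}$ preserves at most one slope, and the centralizer of $\pm\mathrm{id}$ is transitive on slopes. If $S$ is disconnected, a minimal compression is nontrivial on a single orbit of components, and amounts to a minimal compression of the first return map to one of them. The centralizer of that map extends to $Z(\phi)$. This proves (1).

For (2), a nontrivial compression of $\phi$ is the union of a minimal compression $C_1$ and a compression of the map $\phi_1$ induced on the inner boundary of $C_1$. The conjugacy class of $\phi_1$ depends only on the $Z(\phi)$-orbit of $C_1$, so by (1) there are boundedly many choices for it. Now repeat with $\phi_1$. By (C2) the process ends after boundedly many steps, and only finitely many topological types of surface occur in it.
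\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
If $K$ is fibered and $J\le K$, then $J$ is fibered~\cite{Sil,Koc}, and the monodromy of $K$ compresses to that of $J$ (\cite{CG}; see~\cite[Theorem 1.7]{AR}). The conjugacy class of the monodromy of $J$ determines its oriented exterior, and hence determines $J$~\cite{GL}. Apply Theorem~\ref{thm:general}(2) to the fiber of $K$.
\end{proof}

\section{Computing the minimal compressions}\label{sec:alg}

This section proves Theorem~\ref{thm:alg}. Throughout, $S$ is a fixed closed surface. Two parts of the proof of Theorem~\ref{thm:pA} need to be made efficient. Section~\ref{sec:finite} replaces the laminations by curves of polynomial size. Section~\ref{sec:taut} finds taut multicurves without removing waves one at a time, which could take exponentially many steps.

Curves and arcs are given by their normal coordinates in a triangulation, written in binary. The following standard operations take polynomial time~\cite{AHT,SSS,Bell,LY,Lac}:
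\begin{itemize}
\item applying a word in the mapping class group to a multicurve;
\item listing the isotopy classes of the components of a normal $1$-manifold;
\item putting two $1$-manifolds in minimal position, and cutting along one of them;
\item passing to a triangulation of bounded size in which a given curve or arc is simplicial, and converting coordinates in both directions; and
\item writing the word in $\pi_1(S)$ read along a normal curve or arc as a straight-line program, that is, a context-free grammar generating that one word.
\end{itemize}
By repeating the fourth operation, we can make any embedded graph with boundedly many edges simplicial. A construction depending only on the combinatorics of the resulting triangulation then takes constant time.

In particular, the list in Proposition~\ref{prop:step} can be computed in polynomial time. The choices of $P$ are read off from the graph $\bdy V\cup\Sigma$. For each span $B$, put its frontier in minimal position with $P$. Then consider the graph formed by $\bdy V$, the frontier, the arcs of $P\cap B$ that meet $\bdy V$, and one arc from each parallel class of the remaining arcs of $P\cap B$ and $P\cap X$. It has boundedly many edges, and $U(B)$ and the spans $B_e$ can be read off from it.

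\subsection{Computing candidate meridians}\label{sec:finite}

Write $d$ for distance in the curve graph. We use three theorems of Masur and Minsky, with constants depending only on $S$. The curve graph is hyperbolic, and there is an $\varepsilon>0$ so that $d(m,\psi^k(m))\ge\varepsilon k$ for all curves $m$ and pseudo-Anosov maps $\psi$~\cite{MM1}. The meridians of a compression body form a quasiconvex set~\cite{MM2}.

For curves $a$ and $b$ in minimal position, an \emph{$(a,b)$-bicorn} is a curve made of one arc of $a$ and one arc of $b$. Every $(a,b)$-bicorn lies within bounded distance of every geodesic from $a$ to $b$ (\cite{PS}; see also~\cite{Vok}).

\begin{lemma}\label{lem:bicorns}
Given curves $a$ and $b$ with intersection number at least two, one can compute in polynomial time a list of $(a,b)$-bicorns which comes within bounded distance of every point of a geodesic from $a$ to $b$.
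\end{lemma}
\begin{proof}
Choose arcs $J_0\supset J_1\supset\cdots\supset J_s$ in $a$, so that $J_0$ contains $a\cap b$, each $J_{i+1}$ contains half the points of $J_i\cap b$, rounded up, and $J_s$ contains two. Each return of $b$ to $J_i$ closes up along $J_i$ to a bicorn; let $\gamma_i$ be one of these. The bicorns obtained from one $J_i$ have bounded intersection with each other. By counting, some return to $J_{i+1}$ has at most one interior point on $J_i$. So $d(\gamma_i,\gamma_{i+1})$ is bounded, as are $d(a,\gamma_0)$ and $d(\gamma_s,b)$. A sequence from $a$ to $b$ with bounded steps which stays near a geodesic passes near each of its points.
\end{proof}

The next lemma is a version of Theorem~\ref{thm:candidates} for curves. Passing filling arc systems along a path is Webb's technique~\cite{Webb}, and the surgery on bicorns is that of Przytycki and Sisto~\cite{PS}.

\begin{lemma}\label{lem:finite}
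For each $R$ there is a $D$ with the following property. Given curves $z^-,z^+$ and a $(z^-,z^+)$-bicorn $\gamma$ at distance at least $D$ from both, one can compute in polynomial time a list of curves containing a meridian of every compression body which has meridians $x,y$ with $d(x,z^-)\le R$ and $d(y,z^+)\le R$.
\end{lemma}
\begin{proof}
In this proof, bounds may depend on $R$. Choose geodesic curves $z^-=x_0,\dots,x_R=x$ and $z^+=y_0,\dots,y_R=y$, with consecutive curves disjoint or equal. Only $x_0$ and $y_0$ are known to the algorithm.

Let $V$ be a domain whose boundary is at distance at least $R+3$ from $z^+$. Then one arc from each isotopy class of arcs of $y_i\setminus\bdy V$ gives a frame $\Sigma_i$. We can compute $\Sigma_0$. Since $y_{i+1}$ fits $\Sigma_i$, there are boundedly many possibilities for $\Sigma_{i+1}$ given $\Sigma_i$. So we can compute a bounded list containing the frames coming from every $y_i$. The same applies to the $x_i$.

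Next we find an $(x,y)$-bicorn. Suppose $\gamma'=I\cup J$, with $I\subset y_j$ and $J\subset x_i$, and $x_{i+1}\ne x_i$. Then $x_{i+1}$ meets $\gamma'$ only in $I$. If they form a bigon, an innermost one has a side containing $J$, so $\gamma'$ is already isotopic to an $(x_{i+1},y_j)$-bicorn. If not, any arc of $x_{i+1}\setminus\gamma'$ closes up along $I$ to such a bicorn. The new bicorn meets $\gamma'$ at most once. It also meets $\bdy V\cup\Sigma$ boundedly many times, where $V$ is an annulus around $\gamma'$ and $\Sigma$ is a frame coming from $x_{i+1}$. So it lies in a bounded list that we can compute. After $R$ such steps for $x$ and $R$ for $y$, we have a bounded list containing an $(x,y)$-bicorn $\gamma''$ with $d(\gamma,\gamma'')\le4R$.

Among the $(x,y)$-bicorns $I\cup J$ isotopic to $\gamma''$, take one with $J\subset x$ shortest. Push $I$ off $y$, removing as many of the two corners from the intersection as possible. The result forms no bigon with $y$, since a bigon would give a bicorn with shorter $J$. All its intersections with $y$ lie on a segment $t$ of $x$. Apply Lemma~\ref{lem:start} to $t$. The returns to $t$ are the arcs of $y\setminus\gamma''$. So the resulting state has bounded complexity with respect to a frame coming from $y$ for an annulus around $\gamma''$, and again lies in a bounded list that we can compute.

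Finally, apply Proposition~\ref{prop:step} repeatedly, trying at each domain all the listed frames for $y$. Every domain that arises lies in the first one, so its boundary is within $4R+D_0$ of $\gamma$, with $D_0$ depending only on $S$. Thus $D=5R+D_0+3$ suffices.
\end{proof}

If the hypothesis on $\gamma$ fails, we can still run this procedure, abandoning any branch in which the arcs do not form a frame. It halts in polynomial time.

\begin{proposition}\label{prop:list}
Given a word representing a pseudo-Anosov map $\psi$, one can compute in polynomial time a list of curves containing a meridian of every nontrivial compression of $\psi$.
\end{proposition}
\begin{proof}
Fix a curve $z$ and a large integer $k$, depending only on $S$. Let $C$ be a nontrivial compression and $m$ a meridian nearest to $z$. Then $\psi^k(m)$ is a meridian nearest to $\psi^k(z)$, and $d(m,\psi^k(m))\ge\varepsilon k$. By hyperbolicity and quasiconvexity, a geodesic from $z$ to $\psi^k(z)$ passes near both $m$ and $\psi^k(m)$, within a distance independent of $k$.

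So the list from Lemma~\ref{lem:bicorns} for $(z,\psi^k(z))$ contains curves $z^-$ and $z^+$ within distance $R$ of $m$ and $\psi^k(m)$, where $R$ depends only on $S$. If $k$ is large enough, the list for $(z^-,z^+)$ contains a bicorn $\gamma$ at distance at least $D$ from both. Run Lemma~\ref{lem:finite} on all of the polynomially many triples $(z^-,z^+,\gamma)$ arising from these lists.
\end{proof}

\subsection{Computing taut multicurves}\label{sec:taut}

\begin{lemma}\label{lem:taut}
Given a multicurve $A$ and a curve $y$, one can decide in polynomial time whether $y$ is a meridian of $C=S[A]$. If it is not, one can compute in polynomial time a multicurve $A'$ which is taut for $y$ and has $S[A']=C$.
\end{lemma}
\begin{proof}
Delete repeated isotopy classes from $A$ and make it simplicial. The disks bounded by $A$ split $G=\pi_1(C)$ as one of finitely many graphs of groups. The edge groups are trivial, and the vertex groups are trivial or closed surface groups. Let $T$ be the Bass--Serre tree.

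Given a straight-line program for a path in this graph of groups, one can compute a program for its reduced form in polynomial time. This is the method of Lohrey and Schleimer for free products~\cite{LS}, which we recall. The letters of a reduced form are edges and elements of vertex groups. The latter are themselves given by programs, and are compared using the solution of the compressed word problem in surface groups~\cite{Sch}. When two reduced forms are concatenated, a binary search using equality tests for compressed strings finds how much cancels, and at most one new letter is created. (The string algorithms of Plandowski and Hagenah needed here are described in~\cite{Sch}.) So we can decide whether $y$ is trivial in $G$, and can compute distances and midpoints in $T$.

Suppose $y$ is nontrivial. Take a triangulation of bounded size in which $y$ is simplicial, and a maximal tree containing all but one edge of $y$. Each edge $e$ then gives an element of $G$, which is trivial for the edges in the tree. Choose a vertex $v\in T$ minimizing $d_T(v,yv)$; a vertex nearest to the midpoint of $[v_0,yv_0]$ will do, for any $v_0$. Let $A'$ be the normal $1$-manifold with weight $d_T(v,ev)$ on each edge $e$.

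As in Dunwoody's construction of tracks~\cite{Dun}, consider the equivariant map from the universal cover of $S$ to $T$ which sends a lift of the maximal tree to $v$, edges to geodesics, and triangles to tripods. Then $A'$ is the image of the preimage of the midpoints of edges. So the components of $A'$ are trivial in $G$, and the fundamental group of each complementary region fixes a vertex of $T$. Both statements persist when we delete contractible components and repeated isotopy classes.

We have $S[A']\subset C$, so $C$ is obtained by attaching a compression body $C_F$ to each component $F$ of the inner boundary of $S[A']$. The group $\pi_1(C_F)$ is a nontrivial free factor of $G$ which fixes a vertex of $T$. By the Kurosh theorem it is a free factor of the vertex stabilizer, so it is a closed surface group. The fundamental group of a nontrivial compression body with outer boundary $F$ is cyclic or a nontrivial free product. Hence every $C_F$ is trivial, and $S[A']=C$.

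If $y$ fixes $v$, then $y$ misses $A'$. Otherwise a lift of $y$ maps monotonically onto its axis in $T$. A wave would make it cross the same midpoint twice. In both cases $A'$ is taut for $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For each curve $\gamma$ on the list from Proposition~\ref{prop:list}, build the tree of Proposition~\ref{prop:tree}. At a vertex $S[A]$, Lemma~\ref{lem:taut} tests whether all components of $\psi(A)$ are meridians, in which case the vertex is a compression. If some component $y$ is not, the same lemma gives a multicurve taut for $y$. Cutting along it and listing the classes of arcs of $y$ gives the children, as in Lemma~\ref{lem:join}. Each tree has bounded size, so this takes polynomial time.

The invariant leaves are nontrivial compressions of $\psi$, and they include all the minimal ones. Use Lemma~\ref{lem:taut} to test containment between them. Discard repetitions, and any leaf that strictly contains another. What remains is the list of minimal compressions.
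\end{proof}

\end{document}
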